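\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jr}{\langle r\rangle}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}

\begin{document}

\title{Sharp thresholds for the axisymmetrization \\
of two-dimensional viscous vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
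\maketitle

\begin{abstract}
We determine, up to constant factors, how large a localized perturbation
of the Lamb-Oseen vortex can be if it is to become axisymmetric at the
rate given by linear theory. Let $\alpha$ be the circulation Reynolds
number. In self-similar variables and in the Gaussian weighted $L^2$
space, all perturbations of size $c|\alpha|^{1/2}$ relax to axisymmetry
at the rate $|\alpha|^{1/3}$, and this fails for some perturbations of
size $C|\alpha|^{1/2}$. A theorem of Gallay gave the size
$|\alpha|^{1/6}$ and the rate $|\alpha|^{1/3}$, both with a logarithmic
loss. We also show that $|\alpha|^{1/4}$ is the exact size up to which
the non-axisymmetric part of the vorticity is controlled by its own
initial value. The stability proof combines estimates for the Rayleigh
equation with an energy-Casimir functional that is repeatedly adapted
to the solution.
\end{abstract}

\section{Introduction}\label{sec1}

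A strong vortex in a slightly viscous planar flow loses its azimuthal
structure long before it spreads by diffusion. Neighboring circles
rotate at different speeds, so that a disturbance is wound into thin
spirals on which viscosity acts efficiently. A large disturbance,
however, can modify the rotation law on which this mechanism depends.
In this paper we find the amplitude at which this happens for the
Lamb-Oseen vortex.

We consider the vorticity equation $\partial_t\omega + u\cdot\nabla\omega
= \nu\Delta\omega$ in $\R^2$, where $u = K_{BS}*\omega$ and $K_{BS}(x) =
x^\perp/(2\pi|x|^2)$. Given $t_0>0$, we write $\omega(x,t) =
(t+t_0)^{-1}w(\xi,\tau)$ with $\xi = x/\sqrt{\nu(t+t_0)}$ and $\tau =
\log(1+t/t_0)$. Then
\begin{equation}\label{weq}
  \partial_\tau w + v\cdot\nabla w \,=\, \cL w \,:=\, \Delta w +
  \tfrac12\,\xi\cdot\nabla w + w\,, \qquad v \,=\, K_{BS}*w\,.
\end{equation}
The Lamb-Oseen vortices are the equilibria $\alpha G$, where $G(\xi) =
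(4\pi)^{-1}e^{-|\xi|^2/4}$ and $\alpha\in\R$ is the circulation divided
by the viscosity. We work in the space $X = L^2(\R^2,G^{-1}\D\xi)$,
with norm $\|\cdot\|$, and we take perturbations in
\[
  X_1 \,=\, \Bigl\{w\in X \,\Big|\, \int w\dd\xi = 0\,,~
  \int \xi\,w\dd\xi = 0\Bigr\}\,.
\]
Equation \eqref{weq} is globally well-posed in $X$ and leaves $\alpha G
+ X_1$ invariant \cite{GW,Ga}. We denote by $P_r$ the average over the
polar angle, and we set $P_\perp = 1-P_r$. Using the resolvent bound of
Li, Wei, and Zhang \cite{LWZ}, Gallay obtained the following result.

\begin{prop}\label{prop:Ga}{\bf\cite[Theorem~1.3]{Ga}}
There exist $C_1,C_2,\kappa>0$ such that, if $\alpha\in\R$, $w_0\in\alpha
G+X_1$, and $\|w_0-\alpha G\|\le C_1(1+|\alpha|)^{1/6}/\log(2+|\alpha|)$,
the solution of \eqref{weq} with initial data $w_0$ satisfies, for all
$\tau\ge0$,
\[
  \|w(\tau)-\alpha G\| \le C_2e^{-\tau}\|w_0-\alpha G\|\,,\qquad
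  \|P_\perp w(\tau)\| \le C_2\|w_0-\alpha G\|\exp\Bigl(-
  \frac{\kappa(1+|\alpha|)^{1/3}\tau}{\log(2+|\alpha|)}\Bigr)\,.
\]
\end{prop}

Whether this size of perturbations is optimal is left open in
\cite{Ga}. For the linearized equation, the logarithm in the rate can be
removed by Wei's version of the Gearhart-Pr\"uss theorem \cite{Wei}, but
we know of no improvement of the exponent $1/6$. Our main result is the
following.

\begin{thm}\label{thm:main}
There exist $C_1,C_2,\kappa>0$ such that, for all $\alpha\in\R$ and all
$w_0\in\alpha G+X_1$ with
\begin{equation}\label{basin}
  \|w_0-\alpha G\| \,\le\, C_1(1+|\alpha|)^{1/2}\,,
\end{equation}
the solution of \eqref{weq} with initial data $w_0$ satisfies, for all
$\tau\ge0$,
\begin{align}\label{decay1}
  \|w(\tau)-\alpha G\| \,&\le\, C_2\,e^{-\tau}\|w_0-\alpha G\|\,,\\
  \label{decay2}
  \|P_\perp w(\tau)\| \,&\le\, C_2\,e^{-\kappa(1+|\alpha|)^{1/3}\tau}
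  \|w_0-\alpha G\|\,.
\end{align}
\end{thm}

On a smaller ball, the non-axisymmetric part obeys the same bound as for
the linearized equation.

\begin{thm}\label{thm:quarter}
There exist $C_3,C_4,\kappa>0$ such that, if $|\alpha|$ is large enough,
$w_0\in\alpha G+X_1$, and $\|w_0-\alpha G\|\le C_3|\alpha|^{1/4}$, then
\begin{equation}\label{decay3}
  \|P_\perp w(\tau)\| \,\le\, C_4\,e^{-\kappa|\alpha|^{1/3}\tau}
  \|P_\perp w_0\|\,,\qquad \tau\ge0\,.
\end{equation}
\end{thm}

The last theorem shows that neither ball can be enlarged by more than a
constant factor.

\begin{thm}\label{thm:sharp}
There exist $c_0,C_0>0$ such that, whenever $|\alpha|\ge1$ and
$C_0|\alpha|^{1/4}\le A\le|\alpha|^{3/4}$, one can find smooth initial
data $w_0\in\alpha G+X_1$ and a time $\tau_*\ge c_0(A/|\alpha|)^{2/3}$
for which
\begin{equation}\label{sharp}
  \|w_0-\alpha G\|\le A\,,\qquad
  \|P_\perp w_0\|\le C_0A\,e^{-c_0(A^4/|\alpha|)^{1/3}}\,,\qquad
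  \|P_\perp w(\tau_*)\|\ge c_0A\,.
\end{equation}
\end{thm}

\begin{rems}\quad\\[1mm]
{\bf 1.} If \eqref{decay2} holds with some constants $C_2,\kappa$ on the
ball of radius $A = K|\alpha|^{1/2}$, then \eqref{sharp} gives $c_0\le
C_2\exp(-\kappa c_0K^{2/3})$. Hence $K$ stays bounded as
$|\alpha|\to\infty$. In the same way, \eqref{decay3} on the ball of
radius $K|\alpha|^{1/4}$ forces $c_0\le C_0C_4\exp(-c_0K^{4/3})$. Even the
slower rate of Proposition~\ref{prop:Ga} fails beyond the size
$C|\alpha|^{1/2}(\log|\alpha|)^{3/2}$.\\[1mm]
{\bf 2.} The rate $|\alpha|^{1/3}$ is optimal too. Indeed, letting the
amplitude go to zero in \eqref{decay2} gives the same bound for the
linearized semigroup on $P_\perp X_1$, and the supremum on the imaginary
axis of the norm of its resolvent is at least $c|\alpha|^{-1/3}$ for
large $|\alpha|$ by \cite{LWZ}.\\[1mm]
{\bf 3.} For fixed circulation and vortex radius, \eqref{basin} allows
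perturbations of relative size $\nu^{1/2}$, instead of $\nu^{5/6}$ up to
a logarithm. They become axisymmetric in $O(|\alpha|^{2/3})$ turnover
times. We do not determine the largest ball on which \eqref{decay1}
alone holds.
\end{rems}

Both thresholds originate at the center of the vortex. In a disk of
small radius $\rho$, the angular velocity of $\alpha G$ varies by
$|\alpha|\rho^2$, whereas a perturbation of norm $A$ can have vorticity
$A/\rho$. The perturbation therefore dominates at the scale $\rho =
(A/|\alpha|)^{1/3}$. Its own Reynolds number $A\rho$ exceeds one when
$A>|\alpha|^{1/4}$, and its viscous lifetime $\rho^2$ exceeds
$|\alpha|^{-1/3}$ when $A>|\alpha|^{1/2}$. For the Couette flow, a
threshold $\nu^{1/2}$ at low regularity was obtained by Masmoudi and Zhao
\cite{MZ}, and Li, Masmoudi, and Zhao \cite{LMZ} showed that the exponent
is sharp by linearizing at a nearby unstable shear flow. The analog of
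their threshold here is the one of Theorem~\ref{thm:quarter}.
Theorem~\ref{thm:main} goes beyond it, and covers solutions whose
non-axisymmetric part grows by an exponentially large factor before it
decays.

For this reason we do not use Duhamel's formula. We first bound the time
integral of $\|P_\perp w\|^2$ by the viscous dissipation, using only the
inviscid part of the linearized operator. Passing from resolvent bounds
to space-time bounds is a known technique \cite{BZ,CLWZ}, and the
competition between mixing and dissipation that we exploit is the one
of \cite{CKRZ}. We then control the distance from the solution to a
smooth radial profile with an energy-Casimir functional, following
Arnold's idea \cite{Ar}; see \cite{GS} for Oseen's vortex. Together these
estimates show that the distance to the smooth radial profiles is halved
in a time $O(|\alpha|^{-1/3})$. We then change the profile and repeat.

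Section~\ref{sec2} contains the estimates for the Rayleigh equation,
which are turned into space-time bounds in Section~\ref{sec3}.
Theorems~\ref{thm:main} and \ref{thm:quarter} are proved in
Section~\ref{sec4}, and Theorem~\ref{thm:sharp} in Section~\ref{sec5}. A
bound on the Biot-Savart law is given in the appendix. By reflection
symmetry we may assume that $\alpha>0$. Since Proposition~\ref{prop:Ga}
implies Theorem~\ref{thm:main} for bounded $\alpha$, we may also assume
that $\alpha$ is large. Implicit constants in $\lesssim$ and $\approx$
never depend on $\alpha$, nor on the parameters $n,\lambda,r_0,h$
introduced below.

\section{Estimates for the linearized operator}\label{sec2}

\subsection{Basic properties}\label{subsec2.1}

The perturbation $\tilde w = w-\alpha G$ and its velocity $\tilde v$
satisfy
\begin{equation}\label{pert}
  \partial_\tau\tilde w + \div(\tilde v\tilde w) \,=\,
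  (\cL-\alpha\Lambda)\tilde w\,,\qquad
  \Lambda u \,=\, \partial_\theta(\phi u-g\psi)\,.
\end{equation}
Here $(r,\theta)$ are polar coordinates, $\psi = (-\Delta)^{-1}u$, $g =
G/2$, and $\phi = (1-e^{-r^2/4})/(2\pi r^2)$. If $v = K_{BS}*u$, then
$\xi\cdot v = \partial_\theta\psi$, so that $\xi\cdot v$ has zero angular
mean and $\int u\,\xi\cdot v\dd\xi = 0$.

We use the following facts from \cite[Section~2.1 and Lemma~5.1]{Ga}. The
operator $\cL$ is selfadjoint in $X$, and $G^{-1/2}\cL G^{1/2} =
\Delta-|\xi|^2/16+1/2$. The operator $\Lambda$ is skew-symmetric. Both
preserve $X_1$ and $X_\perp = P_\perp X_1$. For $u\in X_1$, the form $E[u]
= -\langle u,\cL u\rangle$ satisfies
\begin{equation}\label{Eform}
  E[u]\ge\|u\|^2\,,\qquad E[u]\,\approx\,\|u\|_H^2 \,:=\,
  \|\nabla u\|^2+\|\xi u\|^2+\|u\|^2\,.
\end{equation}
By parabolic regularity and the basic energy estimate, solutions of
\eqref{pert} in $X_1$ are smooth for $\tau>0$ and belong to $L^2(0,T;H)$
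for every $T$. This justifies the energy identities below.

Let $\jr = (1+r^2)^{1/2}$. Direct calculations give
\begin{equation}\label{Qdef}
  Q(r) := -r^3\phi'(r) = \int_0^r s^3g\dd s \,\approx\,
  \frac{r^4}{\jr^4}\,,\qquad
  \gamma := \frac{rg}{|\phi'|} = \frac{r^4g}{Q}\le4\,,
\end{equation}
as well as $|r\phi''|\lesssim|\phi'|$, $\gamma\lesssim\jr^4g$, and
$|r\gamma'|\lesssim\jr^6g$. Given $\lambda\in\R$, we set $U =
\phi-\lambda$ and define the critical radius by $\phi(r_c) = \lambda$. By
convention $r_c = 0$ if $\lambda\ge\phi(0)$, and $r_c = \infty$ if
$\lambda\le0$. Since $|\phi'|$ varies by a bounded factor on dyadic
intervals,
\begin{equation}\label{Ubound}
  \frac{|\phi'|}{U} = \frac1{r_c-r}+O\Bigl(\frac1{r_c}\Bigr)
  \quad\hbox{on }[r_c/2,2r_c]\,,\qquad
  \Bigl|\frac{\phi'}{U}\Bigr|\lesssim\frac1r\quad\hbox{elsewhere}\,.
\end{equation}

For functions of $r$, we denote by $|f|_2$ the norm in $L^2(r\dd r)$.
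Given an integer $n\ge1$, we set
\[
  \|f\| = |g^{-1/2}f|_2\,,\qquad [f]_n^2 = |f'|_2^2+n^2|f/r|_2^2\,,\qquad
  d(f) = \|f'\|+n\|f/r\|+\|rf\|\,.
\]
Up to constants, $\|f\|$ and $d(f)$ are the norms of $fe^{in\theta}$ in
$X$ and $H$. Note that $\sup|f|\le n^{-1/2}[f]_n$. The stream function of
$ue^{in\theta}$ is $\psi e^{in\theta}$, where $-\Delta_n\psi = u$ and
$\Delta_n = \partial_r^2+r^{-1}\partial_r-n^2r^{-2}$. From $[\psi]_n^2\le
|ru|_2|\psi/r|_2$ we get
\begin{equation}\label{trivial}
  n\sup|\psi| \,\le\, n^{1/2}[\psi]_n \,\lesssim\, n^{-3/2}d(u)\,.
\end{equation}

\subsection{A coercivity estimate}

Let $\cD(f) = |f'|_2^2+\frac72|f/r|_2^2$.

\begin{lem}\label{lem:form}
There exist $c_1,K_1,R_1>0$ with the following property. Let
$\lambda\in\R$ and $0\le\vartheta(r)\le1$. If $0<r_c<\infty$, assume that
$\vartheta$ vanishes near $r_c$ and is even with respect to $r_c$ on
$[r_c/2,3r_c/2]$. Then
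\[
  \int_0^\infty\frac{\vartheta g}{U}\,|f|^2\,r\dd r \,\le\,
  (1-c_1)\cD(f)+K_1\one_{\{0<r_c\le R_1\}}|f(r_c)|^2\,.
\]
\end{lem}

\begin{proof}
The region $r>r_c$ gives a nonpositive contribution. With $s = r^2/4$, we
have
\begin{equation}\label{numeric}
  \frac{r^2g}{\phi} \,=\, \frac{4s^2}{e^s-1} \,\le\,
  \frac{4}{1/s+1/2+s/6} \,<\, 3.1\,,
\end{equation}
which settles the case $r_c = \infty$. Let now $0<r_c<\infty$. For
$0<\delta\le1/2$, set $J = [(1-\delta)r_c,(1+\delta)r_c]$ and $I =
(0,(1-\delta)r_c)$. On $J$ we have $rg/U = \gamma/(r_c-r)+O(1/r_c)$, and
$\gamma|f|^2$ differs from its value at $r_c$ by at most
$C|r/r_c-1|^{1/2}\cD(f)$. As $\vartheta/(r_c-r)$ is odd, the integral over
$J$ is at most $C\delta^{1/2}\cD(f)$.

On $(0,r_c)$, set $f_0 = f-f(r_c)r/r_c$, which vanishes at $r_c$. The
function $p = rU$ is positive there, and $-\Delta_1p = (g/U)p$ by
\eqref{Qdef}. The substitution $f_0 = p\zeta$ thus gives, with all norms
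taken on $(0,r_c)$,
\[
  \int_0^{r_c}\frac gU\,|f_0|^2\,r\dd r \,\le\, |f_0'|_2^2+|f_0/r|_2^2\,.
\]
Moreover $g/U\le4|\phi'|/(rU)$. By \eqref{Ubound} and Hardy's inequality
at $r_c$, the same integral is at most $\frac12|f_0'|_2^2+C|f_0/r|_2^2$.
A convex combination of these two bounds is at most $(1-3c_1)\cD(f_0)$,
for an absolute constant $c_1\in(0,1/50]$. Returning to $f$ by Young's
inequality, we find
\begin{equation}\label{Ibound}
  \int_I\frac gU\,|f|^2\,r\dd r \,\le\, (1-2c_1)\cD(f)+
  C_\delta|f(r_c)|^2\,.
\end{equation}
We fix $\delta$ so that the contribution of $J$ is at most $c_1\cD(f)$.

It remains to remove the last term of \eqref{Ibound} for large $r_c$. On
$I$ we have $r^2g/U\le C\gamma/\delta$, which is less than $3$ for $r$
larger than some fixed $R$. On $(0,R]$, \eqref{numeric} gives
$r^2g/U\le3.2$ once $r_c$ exceeds some $R_1$. The integral over $I$ is
then at most $(32/35)\cD(f)\le(1-2c_1)\cD(f)$.
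\end{proof}

\subsection{The Rayleigh equation}

We now study the equation
\begin{equation}\label{Ray}
  Uu-g\psi \,=\, F \,:=\, r^{-1}(rF_1)'+F_0\,,\qquad
  -\Delta_n\psi \,=\, u\,.
\end{equation}
Inviscid damping estimates for the Rayleigh equation of a vortex can be
found in \cite{BCV}. We need a different kind of bound, in which one
derivative of $u$ is known and the width $h$ of the critical layer can be
chosen freely. Given $0<r_0\le1$, we call a positive, locally Lipschitz
function $h$ {\em admissible} for $(n,r_0)$ if
\[
  h = \frac{r_0}{n}~\hbox{ on }(0,r_0]\,,\qquad
  -\frac23\le\frac{rh'}{h}\le0~\hbox{ on }(r_0,1)\,,\qquad
  0\le\frac{rh'}{h}\le1~\hbox{ on }(1,\infty)\,.
\]
We then define
\[
  \bar r = \max(r,r_0)\,,\qquad \hat r = \min(\bar r,1)\,,\qquad
  \epsilon = h\,\bar r\,\jr^{-4}\,,\qquad
  q = \hat r^{-1/2}h(\hat r)^{-3/2}\,.
\]
Observe that $h\le\bar r/n$, that $\bar rh$ is nondecreasing, that
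$\epsilon\approx h|\phi'|$ for $r\ge r_0$, and that
\begin{equation}\label{weights}
  |rq'|\le\frac q2\,,\qquad
  \jr^2g^{1/2}hq+\frac{g^{1/2}}{\epsilon hq} \,\lesssim\,
  (\bar rh)^{-1/2}\,.
\end{equation}
For $r\le1$ the last bound is immediate. For $r\ge1$ it follows from
$h(1)\le h\le rh(1)$ and the decay of $g$. Finally, let
\[
  S \,=\, \frac{|F_1|}{\epsilon h^2}+\frac{r|F_0|}{\bar r\epsilon h}\,,
  \qquad \cF \,=\, \begin{cases}\|\one_{\{r\ge r_0\}}S\| &
  \hbox{if }n\ge2\,,\\ \|S\| & \hbox{if }n = 1\,.\end{cases}
\]

\begin{prop}\label{prop:Ray}
Let $h$ be admissible for $(n,r_0)$, and let $u$ solve \eqref{Ray} for
some $\lambda\in\R$, with $d = d(u)<\infty$. If $n = 1$, assume that
$\int_0^\infty r^2u\dd r = 0$. Then
\[
  \|u/h\|+n^{1/2}[q\psi]_n \,\lesssim\, d+\cF\,.
\]
\end{prop}

\begin{proof}
We write $\varphi = q\psi$, $Y = \|u/h\|$, and $Z = n^{1/2}[\varphi]_n$.
These quantities are finite.

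\smallskip\noindent{\em Step 1: Cutting out the critical layer.}
Let $r_1 = 8r_0$ if $r_0/2<r_c<4r_0$, and $r_1 = r_0$ otherwise. Then
either $r_c\le r_1/2$ or $r_c\ge4r_1$. We say that $\lambda$ is {\em
resonant} if $4r_1\le r_c<\infty$. In that case we set $h_c = \delta
h(r_c)$, where the absolute constant $\delta\le1/8$ is fixed in Step~3.
Let $\vartheta_0$ be the continuous function that equals $0$ on $[0,1]$,
equals $1$ on $[2,\infty)$, and is affine in between. We define
\begin{gather*}
  \vartheta = \vartheta_0\Bigl(\frac r{r_1}\Bigr)\,
  \vartheta_0\Bigl(\frac{|r-r_c|}{h_c}\Bigr)\,,\qquad
  \cS = (0,2r_1)\cup\{|r-r_c|<2h_c\}\,,\\
  \Theta = \one_{\{r\ge r_0\}}\frac hr+\one_{[r_c/2,2r_c]}
  \frac{h_c}{h_c+|r-r_c|}\,,
\end{gather*}
where everything involving $h_c$ is omitted if $\lambda$ is not resonant.
With $a = \vartheta/U$, equation \eqref{Ray} gives
\begin{equation}\label{split}
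  u \,=\, ag\psi+R\,,\qquad R \,=\, (1-\vartheta)u+aF\,.
\end{equation}

Let $Y_0 = \|\one_\cS u/h\|$. On $(0,2r_1)$ we have $h\gtrsim r/n$. In the
resonant case, the one-dimensional Sobolev inequality on $[r_c/2,2r_c]$
gives $r|u|^2/g\lesssim h(r_c)Yd$ on that interval. Hence
\begin{equation}\label{layer}
  Y_0^2 \,\lesssim\, d^2+dY\,.
\end{equation}
By \eqref{Ubound} we have $\epsilon|a|+\epsilon h|a'|\lesssim\Theta
\lesssim1$. An integration by parts thus yields
\begin{equation}\label{force}
  \Bigl|\int aF\bar f\,r\dd r\Bigr| \,\lesssim\,
  \int_{r_0}^\infty Sh\,\Theta\,(|f|+h|f'|)\,r\dd r\,.
\end{equation}
We also have
\begin{equation}\label{measure}
  \Bigl|(\bar rh)^{-1/2}\bigl(\Theta(|f|+h|f'|)+\one_\cS|f|\bigr)
  \Bigr|_2 \,\lesssim\, n^{-1/2}[f]_n\,.
\end{equation}
Indeed, the term with $f'$ and the first term of $\Theta$ are handled by
$h/r\le1/n$. The second term of $\Theta$ and the critical layer
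contribute at most $C\sup|f|$. On $(0,2r_1)$ we use $(\bar
rh)^{-1/2}\lesssim n^{1/2}/r$. Combining \eqref{weights}, \eqref{force},
and \eqref{measure}, we obtain
\begin{equation}\label{dual}
  \Bigl|\int R\,q\jr^j\bar f\,r\dd r\Bigr| \,\lesssim\,
  (Y_0+\cF)\,n^{-1/2}[f]_n\,,\qquad j = 0,2\,.
\end{equation}

\smallskip\noindent{\em Step 2: The vorticity.}
We test \eqref{split} with $f = u/(gh^2)$. For $r\ge r_0$ we have
$gh(|f|+h|f'|)\lesssim|u|/h+|u'|+r|u|$, so that \eqref{force} gives
\[
  Y^2 \,\le\, Y_0^2+C\cF(Y+d)+Y\|ag\psi/h\|\,.
\]
By \eqref{weights} and \eqref{measure}, $\|ag\psi/h\|\lesssim|(\bar
rh)^{-1/2}\Theta\varphi|_2\lesssim Z$. In view of \eqref{layer},
\begin{equation}\label{YbyZ}
  Y \,\lesssim\, d+\cF+Z\,.
\end{equation}
So far we have used only the values of $S$ on $[r_0,\infty)$, and we have
not used the relation $-\Delta_n\psi = u$.

\smallskip\noindent{\em Step 3: The stream function for $n\ge2$.}
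We test \eqref{split} with $q\varphi$. The left-hand side gives
\[
  \Re\int u\,q\bar\varphi\,r\dd r \,=\, [\varphi]_n^2-|\varphi q'/q|_2^2
  \,\ge\, \cD(\varphi)+\bigl(n^2-\tfrac{15}4\bigr)|\varphi/r|_2^2\,.
\]
If $r_c\le r_1/2$, then $a\le0$. Otherwise we apply Lemma~\ref{lem:form}.
Together with \eqref{dual} this gives, for some $c_2>0$ independent of
$\delta$,
\begin{equation}\label{energyphi}
  c_2[\varphi]_n^2 \,\le\, K_1\one_{\{4r_1\le r_c\le R_1\}}
  |\varphi(r_c)|^2+C(Y_0+\cF)\,n^{-1/2}[\varphi]_n\,.
\end{equation}
Suppose that $4r_1\le r_c\le R_1$. Testing \eqref{Ray} with $\zeta =
(1-|r-r_c|/h_c)_+$, we find
\[
  \Bigl|\int\varphi\,\frac{\zeta g}{q}\,r\dd r\Bigr| \,\lesssim\,
  \int_{|r-r_c|<h_c}\epsilon h\Bigl(\frac{|u|}{h}+S\Bigr)r\dd r
  \,\lesssim\, r_c^{3/2}h_c^{5/2}(Y_0+\cF)\,.
\]
The positive measure $\zeta gq^{-1}r\dd r$ has mass $\approx
r_c^{3/2}h_c^{5/2}$, and $|\varphi-\varphi(r_c)|\le(2\delta)^{1/2}
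[\varphi]_n$ on its support. Hence $|\varphi(r_c)|\le
C(Y_0+\cF)+(2\delta)^{1/2}[\varphi]_n$. We use this bound for one factor
$|\varphi(r_c)|$ in \eqref{energyphi}, and the bound
$n^{-1/2}[\varphi]_n$ for the other. Fixing $\delta$ so that
$K_1(2\delta)^{1/2}\le c_2/2$, we get $Z\lesssim Y_0+\cF$ in all cases.
With \eqref{layer} and \eqref{YbyZ}, this gives $Y+Z\lesssim
d+\cF+(dY)^{1/2}$, and the result follows.

\smallskip\noindent{\em Step 4: The case $n = 1$.}
We remove the nonlocal term by the transformation of Li, Wei, and Zhang
\cite[Section~4.1]{LWZ}. Let
\[
  m(r) = \int_0^rs^2u\dd s\,,\qquad \tilde u = u-\frac{rg}{Q}\,m
  = u-\frac{\gamma m}{r^3}\,.
\]
Then $(\psi/r)' = -m/r^3$ and $(m/Q)' = r^2\tilde u/Q$. Moreover
$(Um-Q\psi/r)' = r^2F$. Integrating from the origin, we obtain
\[
  U\tilde u \,=\, r^{-1}(rF_1)'+\tilde F_0\,,\qquad
  \tilde F_0 \,=\, F_0-\frac{\gamma F_1}{r}-\frac{\gamma}{r^3}
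  \int_0^r(s^2F_0-sF_1)\dd s\,.
\]
The operator $\mathsf Mf = r^{-2}\int_0^rf\,s\dd s$ is bounded on
$L^2(r\dd r)$ by Hardy's inequality. Since $|m|/r^4\le\mathsf M(|u|/r)$,
the bounds on $\gamma$ give $d(\tilde u)\lesssim d$. Since
$|s^2F_0|+|sF_1|\le s(\bar sh(s))^2S(s)$ and $\bar sh(s)$ is
nondecreasing, we also have
\[
  \frac{|\tilde F_0|}{\epsilon h} \,\lesssim\, S+\gamma\jr^4\,\mathsf MS
  \qquad\hbox{for }r\ge r_0\,.
\]
The right-hand side has norm $\lesssim\cF$. Steps~1 and 2 therefore apply
to $\tilde u$, with $\psi$ replaced by zero and $R = \tilde u$. They give
$\|\tilde u/h\|\lesssim d+\cF$ and
\begin{equation}\label{dual1}
  \Bigl|\int\tilde u\,q\jr^2\bar f\,r\dd r\Bigr| \,\lesssim\,
  (d+\cF)[f]_1\,.
\end{equation}

Let $y = qm/r^2 = -qr(\psi/r)'$. By \eqref{weights}, $|q\psi/r|\le
\int_r^\infty(s/r)^{1/2}|y|\,\D s/s$, so that $Z\lesssim|y|_2$ by Hardy's
inequality. As $m(\infty) = 0$, an integration by parts gives
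\[
  |y|_2^2 \,=\, -\int\tilde u\,q\jr^2\bar f\,r\dd r\,,\qquad
  f(r) \,=\, \frac{r}{qQ\jr^2}\int_0^rqQ\,y\,\frac{\D s}{s}\,.
\]
For $s\le r$ we have $Q(s)/Q(r)\lesssim\jr^2(s/r)^2$. Hence
$|f|/r\lesssim\int_0^r(s/r)^{3/2}|y|\,\D s/s$, and
$|f'|\lesssim|f|/r+|y|$. Hardy's inequality gives $[f]_1\lesssim|y|_2$.
Thus $Z\lesssim|y|_2\lesssim d+\cF$ by \eqref{dual1}, and \eqref{YbyZ}
concludes the proof.
\end{proof}

\section{Space-time estimates}\label{sec3}

We introduce the lengths $\ell = \alpha^{-1/6}$ and $\ell_0 =
\alpha^{-1/4}$, and the functions
\[
  h(r) = \begin{cases}\ell^{5/3}\max(r,\ell)^{-2/3}\,, & r\le1\,,\\
  \max(\ell^{5/3}r^{2/3},\ell^2r)\,, & r\ge1\,,\end{cases}\qquad
  h^0(r) = \begin{cases}\ell^2\max(r,\ell_0)^{-1/3}\,, & r\le1\,,\\
  \ell^2r\,, & r\ge1\,.\end{cases}
\]
Both are at least $\ell^2r$, and both are at most $\ell$ for
$r\le1/\ell$. The latter property implies
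\begin{equation}\label{poincare}
  \|u\| \,\le\, \ell\bigl(\|u/h\|+\|\xi u\|\bigr)\,,\qquad
  \|u\| \,\le\, \ell\bigl(\|u/h^0\|+\|\xi u\|\bigr)\,.
\end{equation}
For a function $u$ on $[0,T]$ with velocity $v$, we set
\begin{align*}
  D(u) \,&=\, \|u\|_{L^\infty X}+\|u\|_{L^2H}\,,\\
  \|u\|_\cY^2 \,&=\, \int_0^T\Bigl(\|u/h\|^2+\ell^{-4}\|\xi\cdot v
  \|_{L^\infty}^2+\ell^{-5}\sup_{r\ge1}\|\xi\cdot v\|_{L^2_\theta}^2
  \Bigr)\dd\tau\,,
\end{align*}
where $L^pX = L^p(0,T;X)$ and $L^2H = L^2(0,T;H)$. We denote by $N^r$ and
$N^\theta$ the polar components of a vector field $N$.

\begin{prop}\label{prop:st}
Let $u\in C^0([0,T],X_\perp)\cap L^2H$ be a real solution of
$\partial_\tau u = (\cL-\alpha\Lambda)u-P_\perp\div N$, with $N\in L^2X$.
Then, uniformly in $T$,
\begin{align}\label{st1}
  \|u\|_\cY \,&\lesssim\, D(u)+\ell\,\|(r+\ell)N^r\|_{L^2X}+
  \ell^{3/2}\|(r+\ell)^{1/2}N^\theta\|_{L^2X}\,,\\
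  \label{st2}
  \|u/h^0\|_{L^2X} \,&\lesssim\, D(u)+\|N\|_{L^2X}\,.
\end{align}
\end{prop}

\begin{proof}
We extend $u$ by $e^{(\tau-T)(\cL-\alpha\Lambda)}u(T)$ for $\tau>T$, and
by $e^{|\tau|(\cL+\alpha\Lambda)}u(0)$ for $\tau<0$. By \eqref{Eform} and
the skew-symmetry of $\Lambda$, we have $\|u\|_{L^2(\R,H)}\lesssim D(u)$.
On the whole time axis,
\[
  \partial_\tau u+\alpha\Lambda u \,=\, P_\perp\div M\,,\qquad
  M \,=\, \mathrm{sign}(\tau)\bigl(\nabla u+\tfrac12\xi u\bigr)-
  \one_{[0,T]}N\,.
\]
Let $u_n,\psi_n,M_n^r,M_n^\theta$ be the Fourier coefficients in $\theta$.
Since $u$ is real, it suffices to consider $n\ge1$. The Fourier transform
of $u_n$ in time, at the frequency $-\alpha n\lambda$, solves \eqref{Ray}
with $F_1 = \hat M_n^r/(i\alpha n)$ and $F_0 = \hat M_n^\theta/(\alpha r)$.
Let $h_n$ be admissible for $(n,r_n)$, let $q_n$ be the associated weight,
and set $Z_n(\tau) = n^{1/2}[q_n\psi_n(\tau)]_n$.
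Proposition~\ref{prop:Ray} and Plancherel's theorem give
\begin{equation}\label{modewise}
  \int_\R\bigl(\|u_n/h_n\|^2+Z_n^2\bigr)\dd\tau \,\lesssim\,
  \int_\R\bigl(d(u_n)^2+\|p_1M_n^r\|^2+\|p_2M_n^\theta\|^2\bigr)\dd\tau\,,
\end{equation}
where $\bar r = \max(r,r_n)$ and
\[
  p_1 = \frac{\jr^4}{\alpha n\bar rh_n^3}\,,\qquad
  p_2 = \frac{\jr^4}{\alpha\bar r^2h_n^2}\,.
\]
For $n\ge2$, the functions $p_1,p_2$ are replaced by zero on $(0,r_n)$.

To prove \eqref{st1}, we choose for $n\le\ell^{-2}$
\[
  r_n = \ell\,n^{9/20}\le1\,,\qquad h_n(r) = n^{-1/4}h(\max(r,r_n))\,.
\]
This function is admissible, and $h_n\le h$. We claim that
\begin{equation}\label{pbounds}
  p_1\lesssim\min\bigl(1,\ell(r+\ell)\bigr)\,,\qquad
  p_2\lesssim\min\bigl(1,\ell^{3/2}(r+\ell)^{1/2}\bigr)\,.
\end{equation}
If $n = 1$ and $r\le\ell$, then $p_1\approx p_2\approx\ell^2$. If $r\ge
r_n$, then $p_1\le\ell^6\jr^4/(rh^3)\approx\min(1,\ell r)$. If $r_n\le
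r\le1$, then $n^{1/2}\le(r/\ell)^{10/9}$, so that $p_2\approx\ell^2n^{1/2}
(r/\ell)^{-2/3}\le\ell^2(r/\ell)^{1/2}$. Finally, if $r\ge1$, then
$p_2\lesssim\ell^5r^2/h^2$, and we use $h\ge\ell^2r$ and
$h\ge\ell^{7/4}r^{3/4}$. This proves \eqref{pbounds}. The sum over
$n\le\ell^{-2}$ of the right-hand side of \eqref{modewise} is therefore
bounded by the square of the right-hand side of \eqref{st1}, up to a
constant.

Next, $n|\psi_n|\le Z_n/q_n$. We have $q_n\ge q_n(r_n) =
\ell^{-2}n^{3/5}$ everywhere, and $q_n\ge\ell^{-5/2}$ for $r\ge1$. For the
modes $n>\ell^{-2}$ we use \eqref{trivial}, together with $\|u_n/h\|\le
n\|u_n/r\|\le d(u_n)$. Since $\xi\cdot v = \partial_\theta\psi$, we find
at each time
\begin{align*}
  \|\xi\cdot v\|_{L^\infty} \,&\lesssim\, \ell^2\sum_{n\le\ell^{-2}}
  n^{-3/5}Z_n+\sum_{n>\ell^{-2}}n^{-3/2}d(u_n) \,\lesssim\,
  \ell^2\Bigl(\sum_{n\le\ell^{-2}}Z_n^2+\|u\|_H^2\Bigr)^{1/2}\,,\\
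  \sup_{r\ge1}\|\xi\cdot v\|_{L^2_\theta}^2 \,&\lesssim\,
  \ell^5\sum_{n\le\ell^{-2}}Z_n^2+\ell^6\|u\|_H^2\,.
\end{align*}
This gives \eqref{st1}.

To prove \eqref{st2}, we choose $r_n = \ell_0n^{1/2}$ and $h_n(r) =
n^{-1/3}h^0(\max(r,r_n))\le h^0(r)$ for $n\le\alpha^{1/2}$. This function
is again admissible. Now $p_1\lesssim1$, and $p_2 = p_1nh_n/\bar
r\lesssim1$. For larger $n$ we have $\|u_n/h^0\|\le d(u_n)$ as before.
Summing \eqref{modewise} over $n$ gives \eqref{st2}.
\end{proof}

\section{Nonlinear stability and relaxation to axisymmetry}\label{sec4}

\subsection{The non-axisymmetric part}

Let $\tilde w$ solve \eqref{pert} in $X_1$. We write $\tilde w_r =
P_r\tilde w$ and $\tilde w_\perp = P_\perp\tilde w$, and we denote the
associated velocities by $\tilde v_r$ and $\tilde v_\perp$. The field
$\tilde v_r$ is azimuthal. Hence $\tilde w_\perp$ solves the equation of
Proposition~\ref{prop:st} with
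\begin{equation}\label{Ndef}
  N \,=\, \tilde v_\perp\tilde w+\tilde v_r\tilde w_\perp\,,\qquad
  N^r \,=\, r^{-1}(\xi\cdot\tilde v_\perp)\,\tilde w\,.
\end{equation}
As $\tilde w_r$ has zero mean, the formula $|\tilde v_r| =
r^{-1}|\int_0^r\tilde w_r\,s\dd s|$ gives
\begin{equation}\label{vrad}
  |\tilde v_r| \,\lesssim\, \jr^{-2}\|\tilde w\|\,.
\end{equation}
Moreover $(1+r/\ell)^{2/3}G^{1/2}h\lesssim\ell$ and
$(1+r/\ell_0)^{1/3}G^{1/2}h^0\lesssim\ell_0$. Lemma~\ref{lem:BS} thus
yields
\begin{align}\label{vperp1}
  \|(r+\ell)^{1/2}\tilde v_\perp\|_{L^\infty} \,&\lesssim\,
  \ell^{3/2}\bigl(\|\tilde w_\perp/h\|+\|\tilde w_\perp\|_H\bigr)\,,\\
  \label{vperp2}
  \|\tilde v_\perp\|_{L^\infty} \,&\lesssim\,
  \ell_0\bigl(\|\tilde w_\perp/h^0\|+\|\tilde w_\perp\|_H\bigr)\,.
\end{align}

Until the end of Section~\ref{subsec4.3}, we work under the hypothesis
\begin{equation}\label{boot}
  \sup_{0\le\tau\le T}\|\tilde w(\tau)\| \,\le\, \delta\ell^{-3} \,=\,
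  \delta\alpha^{1/2}\,,
\end{equation}
where $\delta>0$ is small. Implicit constants do not depend on $\delta$ or
$T$.

\begin{lem}\label{lem:Y}
If \eqref{boot} holds with $\delta$ small enough, then $\|\tilde
w_\perp\|_\cY\lesssim D(\tilde w_\perp)$.
\end{lem}

\begin{proof}
Let $B = \|\tilde w_\perp\|_\cY+D(\tilde w_\perp)$, which is finite by
\eqref{trivial}. We have $(r+\ell)|N^r|\le(|\xi\cdot\tilde
v_\perp|+\ell|\tilde v_\perp|)|\tilde w|$, and
$(r+\ell)^{1/2}\jr^{-2}h\lesssim\ell^{3/2}$. Hence \eqref{vrad} and
\eqref{vperp1} give
\[
  \|(r+\ell)N^r\|_{L^2X}\lesssim\delta\ell^{-3}\,\ell^2B\,,\qquad
  \|(r+\ell)^{1/2}N\|_{L^2X}\lesssim\delta\ell^{-3}\,\ell^{3/2}B\,.
\]
By \eqref{st1}, $B\lesssim D(\tilde w_\perp)+\delta B$.
\end{proof}

\subsection{An energy-Casimir estimate}

Let $\bar w(\tau) = e^{\tau\cL}\bar w(0)$ with $\bar w(0)\in X_1$ radial,
so that $\alpha G+\bar w$ is an exact solution of \eqref{weq}. We set $u =
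\tilde w-\bar w$, $u_r = P_ru$, $u_\perp = P_\perp u = \tilde w_\perp$,
and $v = K_{BS}*u$. If $\mathbf V$ is the velocity of the full solution
$w$, then
\begin{equation}\label{ueq}
  \partial_\tau u+\mathbf V\cdot\nabla u+v\cdot\nabla(\alpha G+\bar w)
  \,=\, \cL u\,.
\end{equation}
Since $\xi\cdot\mathbf V = \xi\cdot v = \xi\cdot\tilde v_\perp$, we have
\begin{equation}\label{uenergy}
  \frac12\frac{\D}{\D\tau}\|u\|^2+E[u] \,=\, \frac14\int G^{-1}
  (\xi\cdot v)u^2\dd\xi-\int G^{-1}u\,v\cdot\nabla(\alpha G+\bar w)
  \dd\xi\,.
\end{equation}

Let $\Pi$ be the orthogonal projection of $X_1$ onto the span of the
radial eigenfunctions of $-\cL$ with eigenvalues at most $\ell^{-2}$. We
choose $\bar w(0) = \Pi\tilde w(0)$. The last term in \eqref{uenergy} is
then too large to be estimated directly near the origin, and we cancel it
there by adding a Casimir to the energy.

\begin{lem}\label{lem:step}
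There exists $C_*\ge1$ and, for each $K\ge1$, there exists $\delta>0$ such
that, if $T\le K\ell^2$ and \eqref{boot} holds, then
\[
  \sup_{0\le\tau\le T}\|u(\tau)\|^2+\ell^{-2}\int_0^T\|(1-\Pi)
  \tilde w(\tau)\|^2\dd\tau \,\le\, C_*^2\,\|(1-\Pi)\tilde w(0)\|^2\,.
\]
\end{lem}

\begin{proof}
{\em Step 1: The Casimir.} Let $\chi$ be a smooth radial cutoff function,
equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. We define $W$, $z$, and
$\beta$ by
\[
  W = \alpha G+\chi\bar w\,,\qquad z = (1-\chi)\bar w\,,\qquad
  \nabla W = -\frac\alpha2\,(G+\beta)\,\xi\,.
\]
The function $G^{-1/2}\bar w$ lies in the spectral subspace of the
harmonic oscillator with energies at most $\ell^{-2}$. Its norm in
$H^j(\R^2)$ is thus at most $C_j\ell^{-j}\|\bar w\|$. By Agmon's
inequality and \eqref{boot},
\[
  \|\nabla^j(\chi\bar w)\|_{L^\infty}+\ell^2\|\nabla^j\partial_\tau
  (\chi\bar w)\|_{L^\infty} \,\lesssim\, \delta\ell^{-4-j}\,,\qquad
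  0\le j\le4\,,
\]
and $\|\nabla z\|\lesssim\delta\ell^{-4}$. For a smooth radial function
$f$, one has $|r^{-1}f'|\le\|\nabla^2f\|_{L^\infty}$ and
$|(r^{-1}\partial_r)^2f|\lesssim\min(\|\nabla^4f\|_{L^\infty},
r^{-2}\|\nabla^2f\|_{L^\infty})$. Since $\alpha = \ell^{-6}$, it follows
that
\[
  |\beta|\lesssim\delta\,,\qquad
  |r^{-1}\partial_r\beta|\lesssim\frac{\delta}{(r+\ell)^2}\,,\qquad
  |\partial_\tau\beta|\lesssim\frac{\delta}{\ell^2}\,,\qquad
  |\partial_\tau W|\lesssim\delta\alpha\,.
\]
For small $\delta$, the function $W$ is therefore strictly decreasing in
$r$. With $\sigma_0(\tau) = W(0,\tau)$, we have $\sigma_0-W\approx\alpha
r^2$ for $r\le2$. We can now define a function $k(\sigma,\tau)$ by
\begin{equation}\label{kdef}
  k(W(r,\tau),\tau) \,=\, \frac1{G+\beta}-\frac1G\,,\qquad r\ge0\,.
\end{equation}
It vanishes for $0<\sigma\le\alpha G(2)$. We extend it by zero for
$\sigma\le0$, and by $k(\sigma_0,\tau)$ for $\sigma\ge\sigma_0$. Then $k$
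is Lipschitz, and the chain rule gives
\begin{equation}\label{kbounds}
  |k|\lesssim\delta\,,\qquad
  |\partial_\sigma k|\lesssim\frac{\delta}{\alpha\ell^2+
  |\sigma_0-\sigma|}\,,\qquad
  |\partial_\tau k|\lesssim\frac{\delta}{\ell^2}\,.
\end{equation}
We omit the argument $\tau$ from now on. We have
\begin{equation}\label{kdiff}
  |k(W+u)-k(W)|\,|\nabla W| \,\lesssim\,
  \frac{\delta\,|u|\,|\nabla W|}{\alpha\ell^2+\sigma_0-W}
  \,\lesssim\, \frac{\delta|u|}{\ell}\,.
\end{equation}
The first inequality follows from the bound on $\partial_\sigma k$ if
$|u|\le(\alpha\ell^2+\sigma_0-W)/2$, and from the bound on $k$ otherwise.
For the second one, we use $|\nabla W|\lesssim\alpha\min(r,1)$ and
$\sigma_0-W\approx\alpha\min(r,1)^2$.

Let
\[
  \Phi = \int_0^u(u-y)\,k(W+y)\dd y\,,\qquad
  \Psi = \int_0^uk(W+y)\dd y\,.
\]
Regarding $\Phi$ as a function of $(u,W,\tau)$, we have $\partial_u\Phi =
\Psi$ and $\partial_W\Phi = \Psi-k(W)u$. Since $|\Phi|\lesssim\delta u^2$,
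the functional $\mathcal E = \frac12\|u\|^2+\int\Phi\dd\xi$ satisfies
$\mathcal E\approx\|u\|^2$.

\smallskip\noindent{\em Step 2: The time derivative.}
By \eqref{kbounds}, $|\partial_\tau\Phi|+|\partial_W\Phi\,\partial_\tau
W|\lesssim\delta\ell^{-2}u^2$. By \eqref{kdiff},
$|\nabla\Psi|\lesssim\delta(|\nabla u|+|u|/\ell)$, so that
\[
  \Bigl|\int\Psi\,\cL u\dd\xi\Bigr| \,=\, \Bigl|\int\nabla\Psi\cdot
  \bigl(\nabla u+\tfrac12\xi u\bigr)\dd\xi\Bigr| \,\lesssim\,
  \delta\bigl(\|u\|_H^2+\ell^{-2}\|u\|^2\bigr)\,.
\]
The identity $\int\mathbf V\cdot\nabla\Phi\dd\xi = 0$ gives
\[
  -\int\Psi\,\mathbf V\cdot\nabla u\dd\xi \,=\,
  \int\bigl(\Psi-k(W)u\bigr)\,v\cdot\nabla W\dd\xi\,.
\]
We use these relations in \eqref{ueq}, we add \eqref{uenergy}, and we
recall that $\alpha G+\bar w = W+z$. By \eqref{kdef}, the terms containing
$v\cdot\nabla W$ add up to
\[
  -\int\bigl(G^{-1}+k(W)\bigr)u\,v\cdot\nabla W\dd\xi \,=\,
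  \frac\alpha2\int u\,\xi\cdot v\dd\xi \,=\, 0\,.
\]
We are left with
\begin{equation}\label{dE}
  \frac{\D\mathcal E}{\D\tau}+E[u] \,\le\, C\delta\bigl(\|u\|_H^2+
  \ell^{-2}\|u\|^2\bigr)+I_1+I_2\,,
\end{equation}
where
\[
  I_1 = \frac14\int G^{-1}(\xi\cdot v)u^2\dd\xi\,,\qquad
  I_2 = -\int(G^{-1}u+\Psi)\,(\xi\cdot v)\,\frac{\partial_rz}{r}\dd\xi\,.
\]

\smallskip\noindent{\em Step 3: The remainders.}
As $\xi\cdot v$ has zero angular mean, we may subtract from $u^2$ and from
$G^{-1}u+\Psi$ the same expressions evaluated at $u_r$. Using
$|\partial_u\Psi|\lesssim\delta$, we get
\[
  |I_1|\lesssim\|\xi\cdot v\|_{L^\infty}\|u_\perp\|\,\|u\|\,,\qquad
  |I_2|\lesssim\sup_{r\ge1}\|\xi\cdot v\|_{L^2_\theta}\,
  \|\one_{\{r\ge1\}}u_\perp/r\|\,\|\nabla z\|\,.
\]
Let $D = D(u)$. By Lemma~\ref{lem:Y} and \eqref{poincare}, we have
$\|u_\perp\|_\cY\lesssim D$ and $\|u_\perp\|_{L^2X}\lesssim\ell D$.
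Moreover $\|u\|\le2\delta\ell^{-3}$, and $h\le\ell^{5/3}r$ for $r\ge1$.
Therefore
\[
  \int_0^T|I_1|\dd\tau\lesssim\ell^2D\cdot\ell D\cdot\delta\ell^{-3}
  = \delta D^2\,,\qquad
  \int_0^T|I_2|\dd\tau\lesssim\ell^{5/2}D\cdot\ell^{5/3}D\cdot
  \delta\ell^{-4}\le\delta D^2\,.
\]
Integrating \eqref{dE} and using \eqref{Eform}, we obtain $D^2\le
C\|u(0)\|^2+C\delta(1+K)D^2$. If $\delta$ is small enough in terms of $K$,
then $D^2\le2C\|u(0)\|^2$, where $C$ does not depend on $K$. Finally,
$u(0) = (1-\Pi)\tilde w(0)$, and
\[
  \|(1-\Pi)\tilde w\|^2 \,=\, \|u_\perp\|^2+\|(1-\Pi)u_r\|^2 \,\le\,
  \|u_\perp\|^2+\ell^2E[u]\,.
\]
The time integral of the right-hand side is at most $C\ell^2D^2$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}\label{subsec4.3}

We fix $K = 8C_*^2$ and the corresponding $\delta$. We take $\alpha$ so
large that $e^{K\ell^2}\le3/2$, and we assume that $A = \|\tilde
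w(0)\|\le\delta\ell^{-3}/(8C_*)$. Let $T_*\in(0,\infty]$ be the supremum
of the times $T$ for which \eqref{boot} holds.

We construct times $\tau_j$, starting from $\tau_0 = 0$, and we set $a_j =
\|(1-\Pi)\tilde w(\tau_j)\|$. Lemma~\ref{lem:step} applied from the time
$\tau_j$, together with \eqref{Eform}, shows that
\begin{equation}\label{onestep}
  \|\tilde w(\tau)\|\le e^{-(\tau-\tau_j)}\|\tilde w(\tau_j)\|+C_*a_j\,,
  \qquad \|\tilde w_\perp(\tau)\|\le C_*a_j\,,
\end{equation}
for $\tau_j\le\tau\le\min(\tau_j+K\ell^2,T_*)$. If $\tau_j+K\ell^2\le
T_*$, the integral bound in the lemma provides a time
$\tau_{j+1}\in[\tau_j+K\ell^2/2,\tau_j+K\ell^2]$ such that
$a_{j+1}^2\le2C_*^2a_j^2/K = a_j^2/4$. Otherwise the construction stops.

Thus $a_j\le2^{-j}A$ and $\tau_j\le jK\ell^2$. Iterating \eqref{onestep},
we find for all finite $\tau\le T_*$
\[
  e^\tau\|\tilde w(\tau)\| \,\le\, A+C_*A\sum_{j\ge0}2^{-j}
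  e^{(j+1)K\ell^2} \,\le\, 7C_*A \,<\, \delta\ell^{-3}\,.
\]
By continuity $T_* = \infty$, and \eqref{decay1} holds. The second bound
in \eqref{onestep} gives $\|\tilde w_\perp(\tau)\|\le
2C_*A\,2^{-\tau/(K\ell^2)}$. Since $\ell^{-2} = \alpha^{1/3}$, this is
\eqref{decay2}. \qed

\subsection{Proof of Theorem~\ref{thm:quarter}}

By Theorem~\ref{thm:main}, we have $\|\tilde w(\tau)\|\le\delta/\ell_0$
for all $\tau\ge0$, where $\delta = C_2C_3$ is as small as we wish. We
work on an arbitrary interval $[\tau_0,T]$ and write $D = D(\tilde
w_\perp)$. The energy estimate for $\tilde w_\perp$ gives
$D\lesssim\|\tilde w_\perp(\tau_0)\|+\|N\|_{L^2X}$. Since
$\jr^{-2}h^0\le\ell_0$, it follows from \eqref{Ndef}, \eqref{vrad},
\eqref{vperp2}, and \eqref{st2} that
\[
  \|N\|_{L^2X} \,\lesssim\, \delta\bigl(\|\tilde w_\perp/h^0\|_{L^2X}+
  D\bigr) \,\lesssim\, \delta\bigl(D+\|N\|_{L^2X}\bigr)\,.
\]
For small $\delta$ we deduce that $D+\|\tilde
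w_\perp/h^0\|_{L^2X}\lesssim\|\tilde w_\perp(\tau_0)\|$. By
\eqref{poincare},
\[
  \sup_{\tau\ge\tau_0}\|\tilde w_\perp(\tau)\|^2+\ell^{-2}
  \int_{\tau_0}^\infty\|\tilde w_\perp(\tau)\|^2\dd\tau \,\le\,
  C\|\tilde w_\perp(\tau_0)\|^2\,,\qquad \tau_0\ge0\,.
\]
Hence $(\tau-\tau_0)\|\tilde w_\perp(\tau)\|^2\le C^2\ell^2\|\tilde
w_\perp(\tau_0)\|^2$ for $\tau\ge\tau_0$. The norm of $\tilde w_\perp$ is
thus at least halved over every interval of length $4C^2\ell^2$, and
\eqref{decay3} follows. \qed

\section{Optimality of the thresholds}\label{sec5}

We place a small unstable vortex at the center of $\alpha G$. We then tune
its non-axisymmetric perturbation so that the instability becomes visible
only at a prescribed time, of the order of the viscous lifetime of that
vortex. Concentrating an unstable profile at a small scale is the idea
used for the Couette flow in \cite{LMZ}. As in \cite{BGS,Lin}, we avoid
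any loss of derivatives by controlling the growth of the vorticity through
a weaker norm.

\subsection{An unstable vortex}

Unstable planar vortices were constructed by Vishik \cite{Vi}. We use the
following version, due to Castro, Faraco, Mengual, and Solera.

\begin{prop}\label{prop:CFMS}{\bf\cite[Sections~2--4]{CFMS}}
There exist $n\ge2$ and a radial function $\Omega_*\in C_c^\infty(\R^2)$
with zero mean and velocity $V_*$, such that the linearized Euler operator
\[
  \cA\Omega \,=\, -V_*\cdot\nabla\Omega-\cK\Omega\,,\qquad
  \cK\Omega \,=\, (K_{BS}*\Omega)\cdot\nabla\Omega_*\,,
\]
has an eigenvalue with positive real part, with an eigenfunction in
$L^2(\R^2)$ of the form $f(r)e^{in\theta}$.
\end{prop}

Let $L^2_n$ be the space of functions in $L^2(\R^2)$ that are invariant
under the rotation of angle $2\pi/n$. The velocity $V$ of such a function
has zero mean on all circles centered at the origin. By the Poincar\'e
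inequality on these circles,
\begin{equation}\label{hardyV}
  \|V/r\|_{L^2} \,\le\, \|\nabla V\|_{L^2} \,=\, \|\Omega\|_{L^2}\,.
\end{equation}
This defines $V$ for all $\Omega\in L^2_n$ by density, and shows that
$\cK$ is compact on $L^2_n$. So $\cA$ is a compact perturbation of the
generator of a unitary group, and $e^{t\cA}$ has essential spectral radius
one. Let $P$ be the spectral projection onto the eigenvalues of $\cA$ with
maximal real part. By \cite[Section~V.3]{EN}, $P$ has finite rank, and
there exist $0<\lambda_2<\lambda_1$ and $C_5\ge1$ such that
\begin{equation}\label{dicho}
  \|e^{-t\cA}P\Omega\|_{L^2}\le C_5e^{-\lambda_1t}\|P\Omega\|_{L^2}\,,
  \qquad \|e^{t\cA}(1-P)\Omega\|_{L^2}\le C_5e^{\lambda_2t}
  \|\Omega\|_{L^2}\,,\qquad t\ge0\,.
\end{equation}
Radial functions lie in the kernel of $\cA$, so that $P = PP_\perp$. We
can thus fix a real function $\Omega_0\in C_c^\infty\cap L^2_n$ with
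$P_r\Omega_0 = 0$ and $P\Omega_0\ne0$.

\subsection{Rescaling and an invariant cone}

Given $\eta\in(0,1)$, $\alpha\ge1$, and $0<b\le\alpha^{3/4}$, we set
\[
  \rho = (\eta b/\alpha)^{1/3}\,,\qquad \mu = 1/(b\rho)\,,\qquad
  y = \xi/\rho\,,\qquad t = b\tau/\rho\,.
\]
Note that $\rho\le\eta^{1/3}$, $\rho\,b^{1/9}\le\eta^{1/3}$, and $\tau =
\rho^2\mu t$. We consider the initial perturbations
\begin{equation}\label{data}
  \tilde w(\xi,0) \,=\, \frac b\rho\,(\Omega_*+s\,\Omega_0)(\xi/\rho)\,,
  \qquad s\ge0\,.
\end{equation}
They belong to $X_1$, and their $n$-fold symmetry is preserved by
\eqref{pert}. Let $\bar w$ be the radial solution corresponding to $s =
0$, and let $u = \tilde w-\bar w$. In the frame rotating with angular
velocity $\alpha\phi(0)$, we write $\bar w = (b/\rho)\bar\Omega(y,t)$ and
$u = (b/\rho)\Omega(y,t)$. Then
\[
  \|u\| \,=\, \sqrt{4\pi}\,b\,\|\Omega\|_\rho\,,\qquad
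  \|\Omega\|_\rho \,:=\, \|e^{\rho^2|y|^2/8}\Omega\|_{L^2}\,.
\]
If $\bar V$ and $V$ are the velocities of $\bar\Omega$ and $\Omega$,
equation \eqref{ueq} becomes
\begin{multline}\label{Omeq}
  \partial_t\Omega+(\bar V+V)\cdot\nabla\Omega+V\cdot\nabla\bar\Omega
  +\eta\Bigl(\frac{\phi(\rho|y|)-\phi(0)}{\rho^2}\,\partial_\theta\Omega
  -\frac12G(\rho y)\,y\cdot V\Bigr)\\
  =\, \mu\Bigl(\Delta\Omega+\frac{\rho^2}2\div(y\Omega)\Bigr)\,.
\end{multline}
The coefficients multiplied by $\eta$ are locally bounded, uniformly in
$\rho$. We only consider times such that $\mu t\le\eta$. We have
$\bar\Omega(y,t) = e^\tau(e^{\sigma\Delta}\Omega_*)(e^{\tau/2}y)$ with
$\sigma = (e^\tau-1)/\rho^2\le2\eta$. Therefore
$(1+|y|)e^{|y|^2/8}\nabla(\bar\Omega-\Omega_*)$ and $\bar V-V_*$ tend to
zero as $\eta\to0$, uniformly in $y$, $t$, and the other parameters.

We next use \eqref{uenergy}, in which $\alpha G$ contributes nothing.
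Since $\xi\cdot(\xi-\xi')^\perp = \xi'\cdot(\xi-\xi')^\perp$, the
Hardy-Littlewood-Sobolev inequality gives $\|\xi\cdot
v\|_{L^{10}}\lesssim\|\xi u\|_{L^{5/3}}\lesssim\|u\|$. By H\"older's
inequality and the Gagliardo-Nirenberg inequality, the cubic term in
\eqref{uenergy} is at most $C\|u\|^{14/5}\|u\|_H^{1/5}\le
E[u]+C\|u\|^{28/9}$. Hence
\[
  \frac{\D}{\D\tau}\|u\| \,\le\, \|v\cdot\nabla\bar w\|+C\|u\|^{19/9}\,.
\]
We rescale this inequality, using \eqref{hardyV} and $\rho\,b^{1/9}\le
\eta^{1/3}$. As long as $\|\Omega\|_\rho\le1$ and $\mu t\le\eta$, we obtain
\begin{equation}\label{growth}
  \frac{\D}{\D t}\|\Omega\|_\rho \,\le\, \|\cK\Omega\|_{L^2}+
  o(1)\|\Omega\|_\rho\,,
\end{equation}
where $o(1)\to0$ as $\eta\to0$, uniformly in the other parameters.

Fix $K\ge1+C_5\|\cK\|/\lambda_1$ so large that $\Omega_0$ belongs, for all
$\rho\le1$, to the cone
\[
  \cC \,=\, \bigl\{\Omega \,\big|\, \|\Omega\|_\rho\le
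  K\|P\Omega\|_{L^2}\bigr\}\,.
\]
Then fix $t_*\ge1$ such that
\begin{equation}\label{tstar}
  e^{\lambda_1t_*}>2C_5\,,\qquad
  \frac{e^{\lambda_1t_*}}{C_5K}>1+\frac{C_5\|\cK\|}{\lambda_2}\,
  e^{\lambda_2t_*}\,.
\end{equation}

\begin{lem}\label{lem:cone}
If $\eta$ is small enough, the following holds for all $\alpha$, $b$, $s$
as above. If $t_1\ge0$, $\mu(t_1+t_*)\le\eta$, $\Omega(t_1)\in\cC$, and
$\|\Omega(t_1)\|_\rho\le\eta$, then
\[
  \Omega(t_1+t_*)\in\cC\,,\qquad
  \|P\Omega(t_1+t_*)\|_{L^2}\ge2\|P\Omega(t_1)\|_{L^2}\,.
\]
\end{lem}

\begin{proof}
Suppose that there are counterexamples with $\eta_j\to0$. Then
$\mu_j\to0$. Let $f_j(t)$, for $0\le t\le t_*$, be the corresponding
solution at time $t_1+t$, divided by its norm $\|\cdot\|_{\rho_j}$ at time
$t_1$. That norm is nonzero and at most $\eta_j$. By \eqref{growth} and
Gronwall's lemma, $f_j$ is bounded in $L^\infty(0,t_*;L^2_n)$. By
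\eqref{Omeq} and \eqref{hardyV}, it is equicontinuous in time with values
in the space of distributions. Along a subsequence, $f_j(t)$ thus
converges weakly in $L^2_n$ to some $f(t)$, for every $t$. The quadratic
term in \eqref{Omeq} and the terms multiplied by $\eta$ or $\mu$ vanish in
the limit. Hence $\partial_tf = \cA f$ in the sense of distributions.
Since $V_*$ is smooth and compactly supported, such solutions are unique,
and $f(t) = e^{t\cA}f(0)$.

As $P$ and $\cK$ are compact, $Pf_j(t)$ and $\cK f_j(t)$ converge
strongly. In particular $\|f(0)\|_{L^2}\le1\le K\|Pf(0)\|_{L^2}$. Let $p =
\|Pf(t_*)\|_{L^2}$. By \eqref{dicho} and \eqref{tstar}, we have
$p>2\|Pf(0)\|_{L^2}$ and $p\ge e^{\lambda_1t_*}/(C_5K)$. Integrating
\eqref{growth} and using \eqref{dicho} and \eqref{tstar} again, we find
\[
  \limsup_{j\to\infty}\|f_j(t_*)\|_{\rho_j} \,\le\,
  1+\|\cK\|\int_0^{t_*}\|f(t)\|_{L^2}\dd t \,\le\,
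  1+C_5\|\cK\|\Bigl(\frac p{\lambda_1}+\frac{e^{\lambda_2t_*}}{\lambda_2}
  \Bigr) \,<\, Kp\,.
\]
Both conclusions therefore hold for large $j$, which is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:sharp}}

We fix $\eta$ as in Lemma~\ref{lem:cone}, and we take
\[
  b \,=\, \frac{A}{\sqrt{4\pi}\,\bigl(1+\|e^{|y|^2/8}\Omega_*\|_{L^2}
  \bigr)} \,\le\, \alpha^{3/4}\,.
\]
Then $1/\mu\approx(A^4/\alpha)^{1/3}$. If $A\ge C_0\alpha^{1/4}$ with
$C_0$ large enough, the integer $J = \lfloor\eta/(\mu t_*)\rfloor$ is
positive, and $J\approx(A^4/\alpha)^{1/3}$.

The quantity $\max_{0\le j\le J}\|\Omega(jt_*)\|_\rho$ depends
continuously on the parameter $s$ in \eqref{data}. It vanishes for $s = 0$
and is at least $s\|\Omega_0\|_{L^2}$. We choose $s$ so that it equals
$\eta$. Then $\|\tilde w(0)\|\le A$. By Lemma~\ref{lem:cone} and
induction, we have for $0\le j\le J$
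\[
  \|\Omega(jt_*)\|_\rho \,\le\, K\|P\Omega(jt_*)\|_{L^2} \,\le\,
  K2^{j-J}\|P\Omega(Jt_*)\|_{L^2}\,.
\]
Taking the maximum over $j$ and using $P = PP_\perp$, we get $\eta\le
K\|P\|\,\|P_\perp\Omega(Jt_*)\|_\rho$. Taking $j = 0$, we get
$\|\Omega(0)\|_\rho\le K\|P\|\,2^{-J}\eta$. In the original variables
these are the last two bounds in \eqref{sharp}, at the time
\[
  \tau_* \,=\, \rho^2\mu Jt_* \,\ge\, \tfrac12\,\eta\rho^2 \,\approx\,
  (A/\alpha)^{2/3}\,.
\]
This proves Theorem~\ref{thm:sharp}. \qed

\section{Appendix}\label{sec6}

The following weighted bound on the Biot-Savart law was used in
\eqref{vperp1}, with $(a,b) = (2/3,1/2)$, and in \eqref{vperp2}, with
$(a,b) = (1/3,0)$.

\begin{lem}\label{lem:BS}
Let $0\le b<a<1$ and $l>0$. If $\|(1+r/l)^au\|_{L^2}\le lB$ and $\|\nabla
u\|_{L^2}\le B$, then $v = K_{BS}*u$ satisfies $|v(\xi)|\le
C_{a,b}\,lB\,(1+|\xi|/l)^{-b}$.
\end{lem}

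\begin{proof}
By scaling we may assume that $l = 1$. Let $R = 1+|\xi|$, and let
$\mathcal B$ be the disk of radius $R/2$ centered at $\xi$. For
$\xi'\notin\mathcal B$ we have $|\xi-\xi'|\gtrsim R+|\xi'|$. By the
Cauchy-Schwarz inequality, the contribution of that region to $|v(\xi)|$
is at most
\[
  CB\Bigl(\int\frac{\D\xi'}{(R+|\xi'|)^2|\xi'|^{2a}}\Bigr)^{1/2}
  \,\le\, CBR^{-a}\,.
\]
On $\mathcal B$ we have $1+|\xi'|\ge R/2$, so that $\|u\|_{L^2(\mathcal
B)}\le CBR^{-a}$. Let $t = (a-b)/(1+a)$ and $p = 2/(1-t)$. By H\"older's
inequality and the Gagliardo-Nirenberg inequality on $\mathcal B$, the
contribution of the disk is at most
\[
  CR^t\|u\|_{L^p(\mathcal B)} \,\le\, CR^t(BR^{-a})^{1-t}B^t \,=\,
  CBR^{-b}\,. \qedhere
\]
\end{proof}

\end{document}
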